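# Every quadratic map with an absolutely continuous invariant probability is stochastically stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(x)=x^2+c$, $c>-2$, have an absolutely continuous invariant probability. We prove that, under small symmetric unimodal additive noise, the stationary density is unique and converges in $L^1$ to the invariant density. No growth, summability or recurrence condition is imposed on the critical orbit.

## 1. Introduction

Let $f(x)=x^2+c$ with $-2<c<0$. Take $I=[-b,b]$ with $b$ slightly larger than $|c|$, so that $f(I)\subset\operatorname{int}I$. Consider the Markov chain
$$X_{n+1}=f(X_n)+\varepsilon\omega_{n+1}.$$
The $\omega_n$ are i.i.d., with a bounded even density that is supported in $[-1,1]$ and non-increasing on $[0,1]$. Uniform noise is the basic example. We write *acip* for absolutely continuous invariant probability.

**Theorem.** *If $f$ has an acip $\rho\,dx$, then for small $\varepsilon$ the chain has a unique stationary probability $\rho_\varepsilon\,dx$ on $I$, and $\|\rho_\varepsilon-\rho\|_{L^1}\to0$ as $\varepsilon\to0$.*

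### Previous results

Stochastic stability was proved by Katok and Kifer [KK] for non-recurrent critical orbits. Benedicks and Young [BeY], Tsujii [T], and Baladi and Viana [BV] proved it under Benedicks–Carleson type conditions. By Avila and Moreira [AM], such conditions hold at almost every non-hyperbolic parameter.

The strongest result I know is Shen's [S1]. It gives $L^1$ convergence when $\sum_n|Df^n(c)|^{-1}<\infty$. Ji's recent theorem on Lorenz maps [J] belongs to the same weakly hyperbolic setting. The general criteria of [AA, AV] assume expansion along the random orbits, and [APP] adapts the noise to the map.

An acip exists under much weaker conditions. It is enough that $|Df^n(c)|\to\infty$ [BRSS], and even this is not necessary [Br]. To my knowledge, stability was open even when $|Df^n(c)|\to\infty$. The Theorem removes every hypothesis on the quadratic map other than the existence of the acip. It does not cover the multimodal maps or the biased noise allowed in [S1].

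### Method

The starting point is an idea of Blumenthal and Yang [BY], who used it to estimate Lyapunov exponents. At a given noise level, only a finite part of the critical orbit matters. Outside a neighbourhood $U$ of the critical point one follows the deterministic dynamics. On entering $U$ one discards the past and uses fresh noise, amplified along the bound period.

Here $U$ is chosen from the variance of the accumulated noise. Let $H$ be the typical waiting time to enter $U$. We show that:

1. for $o(H)$ steps, the noisy and deterministic evolutions of a fixed density stay close;
2. the noisy chain forgets its starting point in $o(H)$ steps.

The finiteness of the invariant measure supplies the "$o$" in the second statement.

### Notation and quoted results

Write $x_i=f^i(x)$, $U(s)=(-s,s)$, and
$$D_n(x)=|Df^n(x)|,\qquad S_n(x)=\sum_{i<n}D_i(x)/|x_i|.$$
The *depth* of $x_0,\dots,x_n$ is $\min_{i<n}|x_i|$. The *pullback* of an interval $A\ni x_n$ is the component of $f^{-n}(A)$ containing $x_0$, and $n$ is its *order*. An open interval is *nice* if the orbit of its boundary never enters it. Its pullbacks are then nested or disjoint.

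The operators $\mathcal L$ and $\mathcal L_\varepsilon$ push measures forward without and with noise. Constants $C,\gamma>0$, and those implicit in $\asymp$, depend only on $f$ and the noise law unless stated otherwise.

We use the following facts.

* **(F1)** [BL, MS] All cycles of $f$ are repelling, $f$ is finitely renormalizable and Lebesgue ergodic, and the acip has positive exponent. In particular $\frac1n\sum_{i<n}\mathcal L^i\varphi\to\rho\int\varphi$ in $L^1$ for each $\varphi\in L^1(I)$.
* **(F2)** [MS] Diffeomorphic branches of $f^n$ expand the hyperbolic metrics of intervals and satisfy the Koebe bounds on distortion and nonlinearity. Their domains shrink uniformly as $n\to\infty$. Orbits avoiding a fixed neighbourhood of $0$ expand exponentially, and almost every orbit enters that neighbourhood (Mañé).
* **(F3)** [L, D] For almost every point of the natural extension of the acip, some neighbourhood of $x_0$ pulls back diffeomorphically along the whole past.
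* **(F4)** Decay of geometry [Ly, S2]. Suppose $0$ is recurrent. Let $I_0\supset I_1\supset\cdots$ be the principal nest of the last renormalization, so that $I_{m+1}$ is the central return domain of $I_m$. Let $m_0<m_1<\cdots$ be the indices $m$ for which the first return of $0$ to $I_{m-1}$ misses $I_m$. Then $|I_{m_k+1}|/|I_{m_k}|$ tends to zero exponentially in $k$.

If $0$ is not recurrent, $D_n(c)$ grows exponentially and [S1] applies. So we assume that $0$ is recurrent.

## 2. Two lower bounds for the chain

The usual telescoping argument [T] gives $\gamma_0>0$ such that, for complex $x'$,
$$|x'-x|S_n(x)\le\gamma_0\ \Longrightarrow\ \Big|\frac{x_i'}{x_i}-1\Big|,\ \Big|\frac{Df^{i+1}(x')}{Df^{i+1}(x)}-1\Big|\le\frac1{100}\quad(i<n).\tag{1}$$
Given an initial radius $h$, define the *radii* along an orbit by
$$1/r_n=(1/h+S_n)/D_n.$$

**Lemma 1.** *There is a constant $C_1$ with the following property. Let $J=(z-h,z+h)$. Let $\chi=0$ or $\chi=\chi_0(\cdot/s)$, where $\chi_0\ge0$ is a fixed smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put*
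$$E_n(x)=\frac{(x-z)^2}{h^2}+C_1\varepsilon^2\sum_{i=1}^nr_i^{-2}+\sum_{i<n}\chi(x_i),$$
*$\psi_n=\mathcal L^n(1-E_n)_+$ and $\psi_n'=\mathcal L^n(1-E_n-\chi\circ f^n)_+$. Then*
$$\mathcal L_\varepsilon^N\psi_0\ge\psi_N+\sum_{n<N}\mathcal L_\varepsilon^{N-n}(\psi_n-\psi_n').$$

*Proof.* It suffices to show $\mathcal L_\varepsilon\psi_n'\ge\psi_{n+1}$. Suppose $f^{n+1}(x)=y$ and $E_{n+1}(x)<1$. Put $r=r_{n+1}(x)$, so that $\varepsilon\le r/\sqrt{C_1}$. By (1), the inverse branch $g$ with $g(y)=x$ is holomorphic on a disc of radius $\gamma r$. Let
$$p=|g'|\,(1-E_n-\chi\circ f^n)\circ g.$$

With their signs fixed, $|g'|/|g'(y)|$ and the first two terms of $E_n\circ g$ extend holomorphically to this disc. The extensions are bounded independently of $C_1$. The sum of the cutoff terms has first and second derivatives $O(1/r)$ and $O(1/r^2)$. Indeed, only indices with $|x_i|\asymp s$ contribute, and $\sum_{i\le n}1/(|x_i|D_{n+1-i}(x_i))\le1/r$.

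Thus $|p''|\le C|g'(y)|/r^2$ within $\gamma r/2$ of $y$. The noise has mean zero, so for large $C_1$,
$$\mathbb E\,p_+(y-\varepsilon\omega)\ge p(y)-C\varepsilon^2|g'(y)|/r^2\ge|g'(y)|(1-E_{n+1}(x)).$$
Now sum over $x$. ∎

For a starting point $X_0=x$, put
$$\ell_n^2=\varepsilon^2\sum_{i<n}D_i(x_1)^{-2},\qquad\sigma_n=\ell_nD_{n-1}(x_1).$$
Thus $\sigma_n$ is the size of the linearized noise at time $n$.

**Lemma 2.** *There is $\theta>0$ such that the following holds if $\Theta:=\sum_{0<i<n}\sigma_i/|x_i|\le\theta$. The law of $X_n-x_n$ dominates a symmetric unimodal measure with mass at least $1-C\Theta$, second moment $\asymp\sigma_n^2$ and fourth moment $O(\sigma_n^4)$. Its density is at least $\gamma/\sigma_n$ on $U(\gamma\sigma_n)$.*

*Proof.* A symmetric unimodal measure is a mixture of centred uniform laws (Khinchin). This class is closed under convolution (Wintner).

Consider the uniform law of radius $h$ about $x_i$, and put $\xi=h/|x_i|$. Its image under $f$ dominates $(1-2\xi)_+$ times the uniform law of radius $2|x_i|h(1-\xi)$ about $x_{i+1}$. At each step, make this replacement and then convolve with the noise.

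The second and fourth moments never exceed those of the linearized chain. These are $\sigma_i^2\mathbb E\omega^2$ and $O(\sigma_i^4)$. So step $i$ loses mass $O(\sigma_i/|x_i|)$ and, before scaling by the derivative, second moment $O(\sigma_i^3/|x_i|)$. Since $\sigma_iD_{n-i}(x_i)\le\sigma_n$, the final second moment is at least $(1-C\Theta)\sigma_n^2\mathbb E\omega^2$. By Paley–Zygmund, radii comparable to $\sigma_n$ have definite weight in the mixture. ∎

## 3. The nest

Write $A_k=I_{m_k}=U(a_k)$ and $B_k=I_{m_k+1}=U(b_k)$. Let $q_k$ be the return time of $0$ to $A_k$, and put $R_k=f^{q_k}|B_k$. One application of $R_k$ is a *cycle*. A number $s\in[a_{k+1},a_k)$ has *level* $k$.

We discard finitely many levels, so that $\sum_k\sqrt{a_{k+1}/a_k}$ is as small as needed. In the pointwise estimates below, any bounded number of levels is covered by Mañé's theorem.

Call $I_m\setminus I_{m+1}$, for $m_k\le m<m_{k+1}$, the *rings* of $A_k$. The map $R_k$ sends each ring inside $B_k$ into the next ring outwards. So $|R_k(x)|>|x|$ on $B_k\setminus A_{k+1}$. Also $|R_k(0)|\ge a_{k+1}$.

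**Lemma 3.** *Let $x_n\in A_k$ and $x_i\notin A_{k+1}$ for $i<n$. Suppose that the last visit to $A_k$ before $n$, if any, is outside $B_k$. Then the pullback of $A_k$ is diffeomorphic, and its images before time $n$ miss $A_{k+1}$. If $x_0\in f(A_{k+1})$ and $n\ge q_k$, the pullback does not contain $c+a_{k+1}^2$.*

The hypothesis holds at a first entry to $U(v)$ whenever $a_{k+1}\le v\le a_k$.

*Proof.* At the last visit before $n$, the pullback is a non-central return domain, so it lies in the outer ring. Inductively it lies in a single ring at every earlier visit. Between visits it misses $A_k$, by niceness. In the last assertion, it lies in the innermost ring at time $q_k-1$, whereas $c+a_{k+1}^2$ is then on $\partial I_{m_{k+1}-1}$. ∎

So the first entry maps to $A_k$ extend onto $A_{k-1}$ and have distortion $1+o(1)$. A non-central return branch is $g\circ f$, where the domain of $g$ lies in $f(A_k)$. Hence $|g'|\ge1.9/a_k$.

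Put $d_k=1/D_{q_k-1}(c)$. Lemma 3 gives $d_k\le Ca_k^2/a_{k-1}=o(a_k)$. In the coordinate $u=\pm x/d_k$, with a suitable sign, $R_k$ becomes
$$Q_k(u)=c_k+(1+o(1))u^2.$$
We always have $b_k^2\le Ca_kd_k$, and $b_k^2\asymp a_kd_k$ if $c_k<0$ or $|R_k(0)|\le a_k/2$. For bounded $c_k$, the map $Q_k$ is locally $C^2$-close to $c_k+u^2$. No symmetric interval is $Q_k$-invariant, so $c_k$ has no limit point in $(-2,1/4)$. There are three cases.

* If $c_k\le-1$, then $Q_k$ has a fixed point greater than $1$. Hence $a_{k+1}>d_k$, and $Q_k>0$ outside $A_{k+1}$.
* If $c_k\ge1$, then $Q_k\ge1$.
* Otherwise $1/5<c_k<1$ and $Q_k$ has no fixed point. We call such a level *slow*.

### Passages

At a slow level put $P_k=\{c_k\le u\le2\}$. A *passage* is a maximal sequence of consecutive cycles, each starting in $P_k$. A time is *visible* if it is not strictly inside a passage. A passage of level $k$ avoids $A_{k+1}$, so two passages are nested or have disjoint interiors.

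For $k$ slow and $s\le2d_k$, let $\nu_k(s)$ be the least $n\ge1$ with $Q_k^n(s/d_k)>2$. In all other cases put $\nu_k(s)=1$. Let $N_k=\nu_k(0)$.

At a slow level,
$$\delta(u):=Q_k(u)-u\asymp g+(u-u_*)^2,$$
where $g>0$ and $u_*$ is close to $1/2$. Comparing numbers of steps with $\int du/\delta$ gives $N_k\asymp g^{-1/2}$. It also gives $\delta\asymp\min(j,N_k+1-j)^{-2}$ when $j$ steps remain (Yoccoz's estimate).

Let $\delta_i$ be the successive values of $\delta$ along a passage of $\nu$ cycles. Then
$$(Q_k^i)'\asymp\frac{\delta_i}{\delta_0},\quad\sum_i\delta_i\asymp1,\quad\sum_i\delta_i^{-2}\asymp\nu^5,\quad\sum_{i\le n}\Big(\sum_{j\le i}\frac{\delta_j}{\delta_i}\Big)^2\le Cn^5\quad(1\le n\le\nu).\tag{2}$$
The first relation holds because $\delta_{i+1}/\delta_i$ is the mean of $Q_k'$ over an interval of length $\delta_i$. For the last, write $\delta_i\asymp p_i^{-2}$ as above. Then $\delta_j/\delta_i\le C(1+n^2/p_j^2)$, so the inner sum is $O(n^2)$.

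## 4. Estimates along orbits

Let $y_0,\dots,y_m$ be consecutive visible visits to $A_k$. Let $w_m$ be the absolute derivative from $f(y_0)$ to $f(y_m)$. The derivative from $y_0$ to $y_m$ is then $w_m|y_0|/|y_m|$.

**Lemma 4.** *There is $\Lambda>1$ with the following properties.*

*(a) If $y_0,\dots,y_{m-1}\notin A_{k+1}$, the derivative from $y_0$ to $y_m$ is at least $\gamma\Lambda^m\min_l|y_l|/|y_m|$.*

*(b) Suppose $y_0\in A_{k+1}$ and $y_1,\dots,y_m\notin A_{k+1}$, where visibility refers to the orbit of $f(y_0)$. Then $w_m\ge\gamma\Lambda^m$. If also $y_m\notin B_k$, then $w_m\to\infty$ uniformly as $k\to\infty$.*

*Proof.* Call $y_l$ an *anchor* if $l\ge1$, $y_{l-1}\notin B_k$ and $|y_l|\le0.9a_k$.

By §3, a step that does not end at an anchor multiplies $w$ by at least $1.9$. The exceptions are a step into $P_k$ and a passage, whose factors are at least $\gamma$. Re-entering $B_k$ creates an anchor. Hence $w_j\ge\gamma1.9^j$ along any stretch without anchors.

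Let $y_j$ be the first anchor in (a). The derivative up to $y_j$ is at least $\gamma1.9^j|y_0|/a_k$. By Lemma 3, $A_k$ pulls back diffeomorphically into one half of $A_k$. So this branch expands the hyperbolic metric of $A_k$ at $y_0$ by at least $(a_k+|y_0|)/(2|y_0|)$, and its derivative is at least $\gamma a_k/|y_0|$. The geometric mean of the two lower bounds is $\gamma1.9^{j/2}$.

Between consecutive anchors $j$ steps apart, the hyperbolic expansion is therefore at least $\max(1.05,\gamma1.9^{j/2})\ge\Lambda^j$. Multiply these estimates up to the last anchor, and use the bound on $w$ afterwards. This proves (a).

In (b), the last assertion of Lemma 3 gives
$$w_l\ge\gamma a_k|y_l|/a_{k+1}^2\ge\gamma a_k/a_{k+1}$$
at every anchor. The same geometric mean gives $w_j\ge\gamma1.9^{j/2}|y_j|/a_{k+1}$ at the first anchor, and we continue as before. If there is no anchor and $y_m\notin B_k$, the step leaving $B_k$ lands at distance at least $\gamma\sqrt{a_kd_k}$ from $0$. Its factor is at least $\gamma\sqrt{a_k/d_k}$. ∎

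Put
$$W_k=\sum_{i<q_k}D_i(c)^{-2},\qquad W(s)=W_k\nu_k(s)^5\quad(s\text{ of level }k\ge1),$$
and put $W(s)=1$ for $s\ge a_1$.

**Lemma 5.** *We have $W_{k+1}\asymp W_kN_k^5$. Let $x_0,\dots,x_n$ have depth at least $s$, where $s$ has level $k$.*

*(a) If $n$ is visible, then $S_n\le(C/s)\max\{D_i:i\le n\text{ visible}\}$.*

*(b) If moreover $x_n\in A_k$ and $|x_n|\le2s$, then $D_n\ge\gamma$ and $S_n\le CD_n/s$.*

*(c) If each passage of level $k$ has at most $\nu\ge1$ cycles in the segment, then $\sum_{i\le n}D_i^{-2}\le CW_k\nu^5/s^2$.*

*Proof.* The hyperbolic estimate above shows that the derivative from the first entry to $A_k$ until the first entry to $A_{k+1}$ is at least $1$. So all these first entry maps have derivative at least $\gamma$. With Lemma 4(a), this gives $D_n\ge\gamma$ in (b).

Let $K_k$ be the least constant such that $S_n\le K_kD_n/a_k$ at all first entries to $A_k$. Let $\Delta_l$ be the derivative at the visible visit $y_l$. By (2), the part of $S$ up to the last such visit is at most
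$$C\sum_l\Delta_l\Big(\frac1{\max(|y_l|,s)}+\frac{K_k}{a_k}\Big).\tag{3}$$
For a first entry to $A_{k+1}$ we have $\Delta_l\le C\Lambda^{l-m}\Delta_m$. Hence $K_{k+1}\le C+CK_ka_{k+1}/a_k$, and $K_k$ is bounded.

Let $M$ be the maximum in (a). If $y_m$ is the last visit with $|y_m|\le2^js$, then $\Delta_l\le M\min(1,C2^j\Lambda^{l-m})$ for $l\le m$. Summing over dyadic scales bounds (3) by
$$CM\sum_j\frac{j+1}{2^js}\le\frac{CM}s.$$
The rest of the segment avoids $A_k$. Repeating the argument adds $CM(1/a_k+1/a_{k-1}+\cdots)$. This proves (a). The second inequality of (b) follows by applying the first from each visible time.

Next let $W_k^*$ be the supremum over $y\in A_k$ of $\sum_iD_i(fy)^{-2}$, where $i$ runs below the return time of $y$ to $A_k$. Split a return to $A_{k+1}$ at its visible visits to $A_k$. By (2), the stretch after $y_l$ contributes at most $Cw_l^{-2}W_kN_k^5$ if $y_l\in B_k$. Otherwise it contributes at most $w_l^{-2}W_k^*$. Lemma 4(b) gives
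$$W_{k+1}^*\le CW_kN_k^5+o(1)W_k^*.$$
At a slow level the critical orbit makes the entire passage, so (2) gives $W_{k+1}\ge\gamma W_kN_k^5$. At other levels this is trivial. Therefore $W_k^*\asymp W_k$ and $W_{k+1}\asymp W_kN_k^5$.

In (c), the derivative at $f(y_l)$ is at least $\gamma\Lambda^ls$. So the times after the first entry to $A_k$ contribute at most $CW_k\nu^5/s^2$. By the same estimate at the earlier levels, the earlier times contribute at most $C\sum_{j\le k}W_j/a_j^2$. ∎

It follows that $W(t)\le CW(s)$ for $s\le t$, and that $W$ jumps only by bounded factors.

For $s$ of level $k$, put $i=k$ if $k$ is slow and $s\le2d_k$, and $i=k-1$ otherwise. Then $W(s)\asymp W_i\nu_i(s)^5$. The *bound period* of $\pm s$ consists of its first $\nu_i(s)$ cycles of $R_i$. By (2), the linearized noise generated in this period has size
$$\asymp\varepsilon\sqrt{W(s)}/d_i\tag{4}$$
at the end of the period.

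### Blocks

Divide an orbit into *blocks*. Each block ends at the first visible time at which the derivative from its start is at least $2$. The last block of a finite segment may be incomplete. The deepest point of a block occurs at a visible time.

**Lemma 6.** *Consider a block of depth $s$ with initial radius $r$.*

*(a) The radius at the deepest point is at least $\gamma\min(r,s)$. If the block is complete, its final radius $r'$ satisfies $1/r'\le1/(2r)+C/s$.*

*(b) Let $t\le s$ have level $k$, and suppose that passages of level $k$ have at most $\nu$ cycles in the block. Then, summing over the block,*
$$\sum r_i^{-2}\le CW_k\nu^5t^{-2}(1/r+1/s)^2.$$

*(c) After a bounded number of further blocks, $\sigma\ge\gamma\varepsilon\sqrt{W(s)}/s$ at the block ends.*

*Proof.* Part (a) follows from Lemma 5(a,b).

For (b), we have $S\le C/s$ throughout the block, except during a final passage. So Lemma 5(c) gives the bound, apart from the contribution to $S$ of that passage. If the passage has level $j$ and $n$ cycles, (2) bounds its own sum $\sum(S_i/D_i)^2$ by $CW_jn^5/d_j^4$. This suffices because $d_j\ge s/2$.

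For (c), use the bound period of the deepest point $y$, with $i$ as above. Suppose first that $i$ is slow. The derivative is bounded during the first cycle, and no block ends inside a passage. So the bound period meets boundedly many blocks. If $s\ge d_i/10$, use (4). If $s<d_i/10$, the derivative over the period is $\asymp s/d_i$. Then (4) is multiplied by at least $\gamma d_i/s$ by the next block end.

If $i$ is not slow, then $i=k-1$ and $\sum_{n\le q_i}D_n(y)^{-2}\asymp W_i/s^2$. At the end of the block, the derivative from $y$ is at least $1$. By Lemma 5(c), any remaining part of the cycle contributes $O(W_i/a_i^2)=o(W_i/s^2)$. So most of the noise is generated within the block. ∎

Let $\tau(s)$ be the supremum of the lengths of blocks, complete or not, of depth at least $s$. Put $v_j=N_jq_j$. Put $t_j=|R_j(0)|$ if $j$ is slow, and $t_j=a_{j+1}$ otherwise. Note that $v_j\ge N_jv_{j-1}$.

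**Lemma 7.** *For $\alpha>0$ and $s$ of level $k\ge2$,*
$$\tau(s)\le C_\alpha\sum_{1\le j<k}v_j(t_j/s)^\alpha+\pi(s).$$
*Here $\pi(s)=C\log(4d_k/s)\,\nu_k(s)q_k$ if $k$ is slow and $s\le2d_k$, and $\pi(s)=0$ otherwise.*

*Proof.* Put $L=\log(2a_k/s)$ and $L'=\log(2\max(a_k,d_{k-1})/s)$. By Lemma 4(a), the block has $O(L)$ visible visits to $A_k$, and its passages of level $k$ take time at most $\pi(s)$.

After any other such visit and one cycle of $R_{k-1}$, the derivative from the start of the block is at least $\gamma s^2/(a_kd_{k-1})$. It can therefore double only $O(L')$ times before the next visit. Hence
$$\tau(s)\le CL\big(q_{k-1}+L'\tau(a_k)\big)+\pi(s).$$

Iterate this inequality. Let $L_i,L_i'$ be the factors at level $i$, evaluated at $\max(s,a_{i+1})$. We have $L_i'\le L_i+L_{i-1}$. The term $q_j$ is not multiplied by $L'_{j+1}$. The term $\pi(a_{j+1})$ occurs only for slow $j$, and then $d_j\asymp t_j$.

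So the contribution of level $j$ is at most $Cv_j\log^2(2t_j/s)\prod_{i=j+1}^kCL_i^3$. Since $a_i/a_{i+1}\to\infty$, this is at most $C_\alpha v_j(t_j/s)^\alpha$. ∎

## 5. Returns to the large scale

A time $n\ge1$ is *good* for $x$ if $x_n\in A_1$ and the pullback of $A_0$ is diffeomorphic. Let $G_p(x)$ be the $p$-th good time, and put $G=G_1$. Let $G_J(x)$ be the first such time, now allowing $n=0$, for which the pullback lies in $J$. By niceness, all points of a pullback of $A_1$ of order $n$ have the same good times up to $n$.

Let $Z_k=U(z_k)$ be the pullback of $A_{k-1}$ of order $q_k$ that contains $0$. By Lemma 3 and Koebe, $Z_k$ is nice, $B_k\subset Z_k\subset A_k$, and
$$b_k/z_k\le C\sqrt{a_k/a_{k-1}}.$$

**Lemma 8.** *Let $f^n$ map an interval $Y$ diffeomorphically onto $A_k$, with $k\ge1$. All but a fraction $\frac1{100}+Cs/z_k$ of its points have a good time $n'>n$, with pullback in $Y$, such that the orbit avoids $U(s)\cup B_k$ during $[n,n')$.*

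*Proof.* Let $x\in Z_k\setminus B_k$. Its first return to $A_k$ occurs after time $q_k$. Pull back $A_{k-1}$ along this return. By Lemma 3 the pullback misses $A_k$ at the intermediate times. In particular it misses $R_k(0)$ at time $q_k$.

So $Z_k\setminus B_k$ is partitioned, up to a null set, into diffeomorphic pullbacks of $A_{k-1}$ whose intermediate images miss $A_k$.

Starting from $Y$, wait for the first entry to $Z_k$, apply this partition, wait for the first entry to $Z_{k-1}$, and so on. After reaching $A_0$, wait for $A_1$. By Koebe, the fraction that lands in $B_j\cup U(s)$ on entering $Z_j$ is at most $C(b_j+s)/z_j$. Sum over $j\le k$. ∎

Consider a sequence of intervals $J$ and numbers $v$. We say that $J$ is *wide* for $U(v)$ if $D_n(y)|J|/v\to\infty$ uniformly over $y\in J$, where $n$ is the first entry time of $y$ to $U(v)$.

**Lemma 9.** *Suppose $a_{j+1}\le v=o(z_j)$ and $J$ is wide for $U(v)$. Then eventually at least $98\%$ of the points of $J$ avoid $U(v)$ before time $G_J$.*

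*Proof.* For $y\in J$, let $Y\subset\hat Y$ be the pullbacks of $U(v)\subset A_j$ along its first entry. The points with $\hat Y\subset J$ are handled by applying Lemma 8 to the maximal diffeomorphic pullbacks of $A_j$ in $J$.

The $\hat Y$ that contain a given endpoint of $J$ form a nested sequence $\hat Y_i$. By Lemma 3, the later ones miss the preimage of $0$ in $\hat Y_i$. So they miss one whole side of that preimage.

On that side choose a segment of length $K|Y_i|$ adjacent to the preimage. By Koebe and wideness, we can let $K\to\infty$ while keeping these segments inside $\hat Y_i$ and within $2|J|$ of $J$. They are disjoint, so $\sum|Y_i|=o(|J|)$. ∎

**Lemma 10.** *$\int_{A_1}G_p\,dx<\infty$ for every $p$.*

*Proof.* Apply Lemma 8 to the first entry domains of $A_k$, which shrink as $k\to\infty$. By Lebesgue density, $G<\infty$ almost everywhere.

The map $f^G$ on $A_1$ has full expanding branches, and its iterates extend onto $A_0$. So it has bounded distortion and an ergodic invariant density bounded above and below. Its return times are exactly the good times.

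Pullbacks at late good times are small. So by (F3), a set of positive measure in the natural extension has $x_0\in A_1$, with $A_0$ pulling back diffeomorphically along the whole past. Good times therefore have positive frequency almost everywhere for the acip. Birkhoff's theorem for $f^G$ gives the claim. ∎

Define
$$F(s)=\big|\{x\in A_1:x_i\in U(s)\text{ for some }0\le i<G(x)\}\big|.$$
By bounded distortion, the points of $A_1$ that enter $U(s)$ within $n\ge1$ steps have measure at most $CnF(s)$.

**Lemma 11.**

*(a) For $s\le a_1$, the fraction of $U(s)$ on which $G_p\ge n$ is at most $C|\{x\in A_1:G_p\ge n\}|/F(s)$.*

*(b) There are $\beta_j\to0$ such that $v_jF(s)\le\beta_js/t_j$ for $s\in[a_{j+1},a_j]$, and $v_jF(s)\le\beta_js/a_{j+1}$ for $s\in[a_{j+2},a_{j+1}]$.*

*(c) $F(a_{k+1})\le C\sqrt{a_k/a_{k-1}}\,F(a_k)$ for $k\ge2$.*

*Proof.* Let $s\in[a_{k+1},a_k]$. If $s>a_k/2$, replace it by $a_k$. Then the pullbacks of $U(s)$ along first entries have bounded distortion. Consider those entries that occur before $G$.

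(a) A disjoint subfamily of these pullbacks has total length at least $\gamma F(s)$. If the image of one of their points has $G_p\ge n$, then so does the point itself.

(b) Let $M(t)$ be the integral over $A_1$ of the number of visits to $U(t)$ before $G$. Pulling back $U(t)$ along the same entries gives $M(t)\ge\gamma F(s)t/s$ for $t\le a_k$.

The interval $U(t_j)$ lies in a single pullback of $A_j$ of order $\max(N_j-1,1)q_j\ge v_j/2$. Since $0$ has no good times, no point of $U(t_j)$ has one within $v_j/2$ steps. Nor does any point return to $U(t_j)$ sooner. Hence
$$v_jM(t_j)\le2\int_{\{G\ge v_j/2\}}G\,dx\to0.$$
Now take $(k,t)=(j,t_j)$ and $(k,t)=(j+1,a_{j+1})$.

(c) The first entry branches onto $Z_k$ before $G$ have total length at most $F(a_k)$. A fraction $O(b_k/z_k)$ of each lands in $B_k$. The rest splits into branches onto $A_{k-1}$, as in Lemma 8. By that lemma, at least half of each of these has a good time before entering $Z_k\subset B_{k-1}$. Repeat with the remaining entry branches, and sum the geometric series. ∎

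## 6. The scale set by the noise

Put $\eta(s)=\varepsilon\sqrt{W(s)}/s^2$. Fix a small $\kappa>0$. All $o(\cdot)$ terms now refer to $\varepsilon\to0$ with $\kappa$ fixed. The constants $C,\gamma$ remain independent of $\kappa$.

Since $W$ jumps by bounded factors, we can choose $s_*\to0$ with $\eta(s_*)\asymp\kappa$. Since $W\asymp W_j$ on $[a_j/2,a_j/0.9]$, we can also arrange
$$a_{k+1}\le0.9s_*<s_*\le a_k/2.$$
From now on $k$ denotes this level. Put
$$U=U(s_*),\qquad\nu_*=\nu_k(s_*),\qquad H=1/F(s_*)\le1/s_*,\qquad\bar\eta=\eta/\eta(s_*).$$
Note that $\bar\eta(t)\le C(s/t)^2\bar\eta(s)$ for $s\le t$.

**Lemma 12.** *There are $\alpha>0$ and $T_0=o(H)$ such that*
$$\tau(s)\le CT_0\,\bar\eta(\max(s,s_*))^\alpha\qquad(s\ge0.9s_*).$$
*Also $v_{k-1}\le CT_0$, and $v_k\le CT_0$ if $k$ is slow and $s_*\le3d_k$.*

*Proof.* If $k$ is slow and $s_*\le3d_k$, Lemma 11(b) gives $v_k/H\le\beta_ks_*/t_k$.

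For $j<k$ we have $v_j/H\le\beta_{k-1}$. Use Lemma 11(b,c), the monotonicity of $F$, and $v_i\ge N_iv_{i-1}$. They show that $v_j/H$ is also at most a constant times each of
$$\frac{a_{j+1}}{t_j},\quad\frac{s_*}{a_k},\quad\frac1{N_{j+1}\cdots N_{k-1}\nu_*},\quad\text{and, if }j\le k-2,\quad\frac{a_k}{a_{k-1}},\quad\Big(\frac{a_{k-1}}{a_{j+1}}\Big)^{1/3}.$$
On the other hand, Lemma 5 gives
$$1/\bar\eta(t_j)\le C^{k-j}(t_j/s_*)^2(N_{j+1}\cdots N_{k-1}\nu_*)^{5/2},$$
and $C^{k-j}=O(t_j/s_*)$. Take a weighted geometric mean of the bounds on $v_j/H$. We obtain $\alpha\in(0,2/5]$ and $T_0=o(H)$ such that $v_j\le T_0\bar\eta(t_j)^\alpha$ whenever $t_j\ge s_*$. Enlarge $T_0$ so that the assertion about $v_k$ holds.

Inserting this in Lemma 7 bounds the sum there. It also bounds $\pi(s)$ when $s$ has level $i$ and $t_i\ge\max(s,s_*)$.

In the remaining case, put $t=\max(t_i,s_*)$. Then $\pi(s)\le Cv_i\min(1,\nu_i(s)/\nu_i(t))$ and $v_i\le CT_0\bar\eta(t)^\alpha$. Moreover $\bar\eta(s)\asymp\bar\eta(t)(\nu_i(s)/\nu_i(t))^{5/2}$. The claim follows because $\alpha\le2/5$. ∎

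## 7. Intervals that the chain can follow

An interval $J$ of radius $h$ is *ripe* if each $y\in J$ is the endpoint of an orbit segment, possibly trivial, with the following properties:

* its depth is at least $0.9s_*$;
* its passages of level $k$ have at most $2\nu_*$ cycles;
* its final radius, computed from the initial radius $s_*$, is at most $h/\gamma_1$.

The constant $\gamma_1$ is fixed in Lemma 14 and does not depend on $\kappa$. In particular, $J$ is ripe if $h\ge\gamma_1s_*$.

Write $J'$ for the middle half of $J$, and $e(y)$ for the first entry time to $U$. The *cost* of $y$ is $\varepsilon^2\sum_{1\le n\le\min(e(y),H)}r_n^{-2}$, where the initial radius is $h$.

**Lemma 13.** *There is $T=o(H)$, with $T\to\infty$ and $T\ge T_0$, such that uniformly over ripe $J$:*

*(a) the integral of the cost over $J'$ is at most $C\kappa^2|J|$;*

*(b) $\min(e,G_J)\le T$ on all of $J'$ except a set of measure $o(|J|)$.*

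*Proof.* Given $y\in J'$, prepend its segment and divide the resulting orbit into blocks. Let block $l_0$ contain $y$. Let $\tilde r_l$ be the radius of the extended orbit at the start of block $l$. Let $s_l$ be the depth of block $l$, but set $s_l=s_*$ for $l\le l_0$.

The true radii are at least $\gamma_1$ times those of the extended orbit. By Lemma 6,
$$\frac1{\tilde r_{l+1}}\le C\sum_{j\le l}\frac{2^{j-l}}{s_j},\qquad\text{cost}\le C\kappa^2\Big(1+s_*^2\sum_{l>l_0}s_l^{-2}\Big).\tag{5}$$

(a) Call a time $m<e(y)$ *free* if the interval between $0$ and $y_m$ pulls back into $J$, with distortion at most $C_2$ from every intermediate time. Here $C_2$ is a large constant.

Fix $m$, a monotone branch of $f^m$ and a side of $0$. Let $D$ be the derivative at the preimage of $0$. The integral of $y_m^{-2}$ over the free points is at most $C/(s_*D)$. If there are any free points, the pullback of the corresponding half of $U(s_*/C_2^2)$ has length at least $\gamma s_*/D$. Its points first enter $U(s_*/C_2^2)$ at time $m$, so all these pullbacks are disjoint. Hence
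$$\int_{J'}\sum_{m\text{ free}}y_m^{-2}\,dy\le C|J|/s_*^2.\tag{6}$$

Blocks with $s_l\ge a_1$ contribute at most $CH\le C/s_*$ to the last sum in (5). For the others we prove the following.

*Claim.* Let $l>l_0$, and let $s=s_l$ have level $i\ge1$. Then one of two alternatives holds:

* one of the blocks $l-C,\dots,l$ contains a free time $m$ with $|y_m|\le s$;
* there is $j<l$ with $l-j\le C\log(2s/s_j)$, such that $j=l_0$ or $s_j<\max(s/2,a_{i+1})$.

Let $m$ be the deepest time of block $l$. Let $[m',m]$, with $m'\ge0$, be the longest window in which the orbit avoids $U(\max(s/2,a_{i+1}))$. Let $l'$ be the block containing $m'-1$, or put $l'=l_0$ if $m'=0$. If $l-l'\le C$, take $j=l'$. Assume therefore that $l-l'$ is large.

We first pull back, through the window, the interval from $y_m$ to a distance $\gamma s$ beyond $0$. Lemma 3 does this unless $y_m$ ends a run of $R_i$-cycles in the window. In that case write the last cycle as $u=Q_i(u')$, where $|u'|\ge u/2$.

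* If $c_i\le-1$, then $u\le C|c_i|$, so our interval lies in $(c_i,u]$. It pulls back along the run, each time into the interval between $0$ and the orbit point. Lemma 3 then applies from the start of the run.
* If $c_i>0$, then $u\le5$. The run consists of boundedly many cycles and at most one passage, so it meets boundedly many blocks. Replace $m$ by the start of the run, where Lemma 3 applies.

Lemma 5(b) and (1) give space $\gamma s$ on the other side of $y_m$. By Koebe, the interval between $0$ and $y_m$ pulls back to time $m'$ with bounded distortion. By (1), $m$ is then free unless $r_{m'}D_{m-m'}(y_{m'})\le Cs$.

The ratio $r_n/D_n$ is non-increasing. So by Lemma 5(b), the left side is at least $\gamma2^{l-l'}\tilde r_{l'+1}$. If $m$ is not free, (5) therefore gives $j\le l'$ with $2^{(l-j)/2}\le Cs/s_j$. Replace $j$ by $l_0$ if $j\le l_0$, and by $l'$ if $s_j>s_{l'}$. This proves the Claim.

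Iterate the Claim. Any two successive steps that do not end at $l_0$ at least halve the depth. So block $l$ occurs within $C\log(2s_l/t)$ blocks after a free time $m$ with $t=|y_m|\le s_l$, or after block $l_0$ with $t=s_*$. The terms $s_l^{-2}$ charged to one such time sum to $O(t^{-2})$. Now (5) and (6) give (a).

(b) We have $\tilde r_{l_0+1}\ge\gamma s_*$. As long as $\tilde r_l\le\gamma s_l$, Lemma 6(a) gives $\tilde r_{l+1}\ge1.5\tilde r_l$. These blocks have depth at least $\gamma1.5^{l-l_0}s_*$, so by Lemma 12 they take total time $O(T_0)$.

Within time $O(T_0)$, the orbit therefore enters $U$ or reaches a time $m$ with $r_m\ge\gamma|y_m|$. In the second case, a neighbourhood of $y$ in $J$ maps with bounded distortion onto an interval of radius $\gamma|y_m|$ about $y_m$.

By (F2) and Koebe, the pullback of $A_0$ at time $G_p(x)$ has length $o(|x|)$ as $p\to\infty$, uniformly in $x$. Fix $p$ so large that these pullbacks stay in our interval for all points in its middle half.

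By Lemma 10, there is $T_1\to\infty$ with $T_1=o(H)$ and $|\{x\in A_1:G_p\ge T_1\}|=o(1/H)$. By Lemma 11(a), all but a fraction $o(1)$ of that middle half has $G_p<T_1$. A Vitali covering proves (b), with $T=CT_0+T_1$. ∎

We identify points with Dirac masses, and intervals with their uniform probabilities. Put $\mathcal P_N=T^{-1}\sum_{N\le n<N+T}\mathcal L_\varepsilon^n$. In the next two definitions, $p$ and $K$ may depend on $\kappa$. They do not depend on $\varepsilon$ or on the member of the family considered.

* A probability $\lambda$ *mixes* if, for each $N\in[KT,\sqrt{TH}]$, we have $\mathcal P_N\lambda\ge p\psi$ for some probability density $\psi$ with $\|\psi-\rho\|_1\le1/2$.
* It *leads to* a family if $\mathcal L_\varepsilon^N\lambda\ge\sum_{n\le KT}\mathcal L_\varepsilon^{N-n}\lambda_n$ for all $N>KT$. Here the $\lambda_n$ are mixtures of members of the family, with total mass at least $p$.

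A probability that leads to a mixing family mixes.

**Lemma 14.** *For $x\in I$, let $n\ge1$ be the first time at which $x_n\in U$ or $\ell_nS_n(x_1)>\theta$. Then $x$ leads to the interval $J$ of radius $\gamma\sigma_n$ about $x_n$. We have $J=f^{n-1}(J_0)$, where $J_0\ni x_1$ has length $\asymp\ell_n$ and satisfies (1) for $n-1$ steps. The interval $J$ is ripe, unless $x_n\in U$ and $\sigma_n<s_*$. In that case $x$ leads to points of $U$.*

*Proof.* Divide the orbit of $x_1$ into blocks. Let $\sigma^{(l)}$ be the noise size at the start of block $l$. It at least doubles with each block.

Before time $n$ we have $\sigma_i\le\theta|x_i|$, so $\sigma^{(l)}\le Cs_l$. With Lemma 6(c), this gives
$$\bar\eta(s_l)\le C_\kappa\min\big(1,\ \sigma^{(l+C)}/s_*,\ s_*/\sigma^{(l)}\big),$$
apart from boundedly many final blocks. Lemma 12 gives $n\le C_\kappa T_0$. Lemma 2 applies because $\Theta\le\ell_{n-1}S_{n-1}(x_1)\le\theta$.

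Lemma 6(a,b) gives $\varepsilon S_{n-1}(x_1)/D_{n-1}(x_1)\le C\kappa$. Hence $\ell_nS_{n-1}(x_1)\le\theta+C\kappa\le2\theta$, and (1) gives $J_0$.

Orbits from $J_0$ stay within relative distance $1/100$ of the orbit of $x_1$. So they have depth at least $0.9s_*$, and their passages of level $k$ have at most $\nu_*+1$ cycles.

If $x_n\notin U$, then $\ell_nS_{n-1}(x_1)\ge\theta/2$ or $\sigma_n\ge\theta s_*/2$. In either case $J$ is ripe for a suitable $\gamma_1$. The case $x_n\in U$ is immediate. ∎

**Lemma 15.** *Let $\kappa$ be small and let $J$ be ripe. If $G_J\le e$ on at least a quarter of $J'$, then $J$ mixes. Otherwise $J$ leads to points of $U$. In the latter case, if $J$ is wide for $U$, it leads to points of $U(\delta s_*)$ for each fixed $\delta>0$.*

*Proof.* In the first case let $Y=\{y\in J':G_J\le\min(e,T)\}$. By Lemma 13(b), $|Y|\ge|J|/10$. The set $Y$ meets each branch of $f^{G_J}$ in an interval. Push this interval forward and divide by the length of the branch. The resulting densities have uniformly bounded variation, so (F1) applies to them uniformly.

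Remove from $Y$ the points that enter $U$ by time $2\sqrt{TH}$. They have measure $o(|J|)$. Remove also the points with cost above $1/(4C_1)$. They have measure $O(\kappa^2|J|)$.

On what remains, $1-E_n\ge1/2$ in Lemma 1 with $\chi=0$. The time averages of the deterministic images of this set, normalized, are within $O(\kappa^2)+o(1)$ of $\rho$. So $J$ mixes.

In the second case, at least half of $J'$ has $e\le T$ and cost $O(\kappa^2)$. For each such point let $Y$ be the pullback of $U$ along its first entry. By Lemma 3 and Koebe, the radii are comparable throughout $Y$. Moreover its points avoid $U(2s)$ before time $e$, where $s=\gamma s_*$. Use Lemma 1 with cutoff scale $s$. Then $1-E_e\ge1/8$ on the part of $Y$ in the middle three quarters of $J$.

If some $Y$ has length at least $|J|/10$, a definite mass lies in $U$ at that single time.

Otherwise every $Y$ lies in the middle three quarters. This is always so when $J$ is wide. By Vitali and Koebe, the parts of the $Y$ that land in $U(\min(s,\delta s_*))$ cover a definite fraction of $J$. Their weight belongs to the terms $\psi_n-\psi_n'$ of Lemma 1. ∎

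## 8. Leaving the critical neighbourhood

**Proposition 16.** *Fix a small $\kappa$. Every sequence $\varepsilon\to0$ has a subsequence along which all points of $I$ mix, for some $T=o(H)$.*

*Proof.* In this proof constants may depend on $\kappa$ and on the subsequence. By Lemmas 14 and 15, it suffices to treat points of $U$.

Pass to a subsequence along which $s_*/a_k$ converges. If the limit is zero, put $(j,v)=(k,s_*)$. Otherwise put $(j,v)=(k-1,a_k)$. In both cases
$$a_{j+1}\le v=o(a_j),\qquad s_*\le v\le Cs_*.$$
We may assume that $v/d_j$ and $c_j$ converge in the extended line. The *resonant* case is the one in which $v\asymp d_j$ and $c_j$ is bounded.

We use one observation repeatedly. Let $J_0,J,n$ be as in Lemma 14. The images of $J_0$ before $J$ miss $0$. So a good time whose pullback lies in one of these images cannot occur before time $n$. We may therefore check the hypothesis of Lemma 15 on the preimage of $J'$ in any of them.

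**Case 1: no resonance.**

Let $x\in U$, and take $J_0,J,n$ from Lemma 14. We first show that $t:=|J_0|\ge\gamma s_*^2$.

Let $R_i$ be the map in the bound period of $s_*$. If $i$ is slow, non-resonance gives $s_*=o(d_i)$. Follow $x$ through its first $R_i$-cycle and, if $i$ is slow, the passage that follows. This stretch does not return to $U$ before its end.

By Lemma 5 and (2), its sum $S(x_1)$ is $O(1/(a_id_i))$, or $O(d_i^{-2})$ if $i$ is slow. Both are $O(s_*^{-2})$. If $n$ precedes the end of the stretch, then $\ell_n>\theta/S_n\ge\gamma s_*^2$. Otherwise $\ell_n\ge\gamma\varepsilon\sqrt{W(s_*)}\ge\gamma s_*^2$.

Next, $J_0$ is wide for $U(v)$. To see this, pull back $A_j$ along the first entry of $y\in J_0$. If the pullback does not contain $[c,c+a_{j+1}^2]$, it has an endpoint within $Ct$ of $y$. The entry derivative is then at least $\gamma a_j/t$, which suffices.

Otherwise Lemma 3 shows that the order is $q_j-1$, so the derivative is $\asymp1/d_j$. Failure of wideness would give $t\le Cvd_j$. Then $v\le Cd_j$, and
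$$d_j/5\le|R_j(0)|\le v+Ct/d_j\le Cv.$$
This is resonance, which we have excluded.

By wideness and (1), no orbit from $J_0$ enters $U(v)$ before reaching $J$. By Lemma 5(b), $J$ is wide for $U$, and in particular it is ripe. By Lemma 15, it now suffices to treat $|x|\le\delta s_*$ for a small fixed $\delta$. For these points, $c$ is close to the centre of $J_0$.

If $v=o(z_j)$, Lemmas 9 and 15 show that $J$ mixes. Otherwise we may assume $z_j\le Cv$. This forces $j=k$, because $a_k=o(z_{k-1})$.

Consider the first entry domains of $A_k$. The one containing $c$ has length $O(z_k^2a_k/a_{k-1})=O(ta_k/a_{k-1})$. At most one domain meeting $J_0$ has length above $t\sqrt{a_k/a_{k-1}}$. Indeed, if there were two, the extension of each onto $A_{k-1}$ would meet the other. By Lemma 3 they would then have the same order, and would coincide.

So one side of $c$ in the preimage of $J'$ is wide for $A_k\supset U$. Apply Lemma 9 at level $k-1$ to that side. More than a quarter of $J'$ then has $G_J\le e$, so $J$ mixes.

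**Case 2: resonance.**

Here $v=o(b_j)$, so $v=o(z_j)$. Put
$$\eta_0=\varepsilon\sqrt{W_j}/d_j^2,\qquad\nu=\nu_j(s_*).$$
Then $\eta_0\nu^{5/2}\asymp1$. By Lemmas 2 and 5, for bounded $u$ one noisy cycle dominates a transition $u\mapsto Q_j(u)+\xi$ of mass $1-O(\eta_0)$. The variable $\xi$ is symmetric, with second moment $\asymp\eta_0^2$ and fourth moment $O(\eta_0^4)$. Its density is at least $\gamma/\eta_0$ on $U(\gamma\eta_0)$.

Call $x$ an *exit point* if, at some time $m$ before the stopping time of Lemma 14,
$$1.5v\le|x_m|\le Cd_j\quad\text{and}\quad\sigma_m\ge\gamma d_j.$$
Exit points mix. Indeed, the image of $J_0$ at time $m$ has length $\asymp d_j$ and misses $U(v)$. The pullbacks of $A_j$ along its first entries to $U(v)$ miss $0$, so their derivatives are at least $\gamma a_j/d_j$. The image is therefore wide, and Lemmas 9 and 15 apply.

It remains to show that points of $U$ lead to exit points.

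*Case 2a: $\nu$ is bounded.* Then $\eta_0\asymp1$. For a large fixed $M$, the points with $M\le|u|\le M^3$ are exit points, with $m=q_j$. This is because $\ell_mS_m\le C\eta_0/M^2+o(1)$.

The maps $Q_j$ converge to $u^2+c_\infty$, with $c_\infty\notin(-2,1/4)$. For this limit, every point can be driven to infinity by arbitrarily small jumps. If $c_\infty\ge1/4$, always jump to the right. If $c_\infty\le-2$, the points that escape or land on the positive fixed point are dense, and that fixed point repels to the right.

By compactness, the chain reaches exit points with definite probability in boundedly many cycles. Finally, $U\subset B_j$ gives $q_j/H\le q_j|\{x\in A_1:G\ge q_j\}|\to0$. So we may take $T\ge q_j$.

*Case 2b: $\nu\to\infty$.* Level $j$ is slow. Write $u=u_*+z$, and put $\zeta=M/\nu$ for a large fixed $M$. Note that $\sqrt g\le C/\nu$.

A point with $z\in[\zeta,2\zeta]$ has $\asymp\nu/M$ cycles left in its passage, so it lies outside $U$. At the end of the passage, (2) gives $\sigma_m\asymp M^{-5/2}d_j$ and $\ell_mS_m\le CM^{-5/2}$. So it is an exit point.

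Put $h=\sqrt g+K\eta_0^{2/3}$, with $K$ large. Eventually $h\le\zeta$. Discard the transitions with $|\xi|>h/10$, and normalize. This loses mass $O(\eta_0)$ per cycle and keeps the second moment $\asymp\eta_0^2$.

After its first cycle, a chain started in $U$ has $u>0.1$ and $z<\zeta$. It keeps $u>0.1$, and it cannot jump over $[\zeta,2\zeta]$.

Consider $\Phi(z)=h^{-1}\arctan((z-h)/h)$. The deterministic part of a cycle increases $\Phi$ by at least
$$\gamma\,\frac{g+z^2}{h^2+z^2}.$$
The noise changes the mean of $\Phi$ by at least $-C\eta_0^2/h^3\ge-C/K^3$. For $|z|\le h/2$ it increases the mean by at least $\gamma\eta_0^2/h^3$, because $\Phi''\ge\gamma h^{-3}$ on $[-0.7h,0.7h]$.

For large $K$, the total drift is thus at least $\gamma$ when $|z|\ge h/2$. When $|z|\le h/2$ it is at least $\gamma(g/h^2+\eta_0^2/h^3)\ge\gamma_K>0$.

Since $|\Phi|\le2/h$, the chain reaches $[\zeta,2\zeta]$ within $C/h$ cycles with probability at least $1/2$. The discarded mass is $O(\eta_0/h)=o(1)$. The elapsed time is $O(q_j/\sqrt g)=O(v_j)=O(T_0)$, by Lemma 12. ∎

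## 9. Proof of the Theorem

Fix a small $\kappa$ and a subsequence as in Proposition 16. Put $\mathcal P=\mathcal P_N$ with $N=\lceil KT\rceil$.

Two probability densities within $1/2$ of $\rho$ have common mass at least $1/2$. So $\mathcal P$ contracts total variation between probabilities by the factor $1-p/2$. Its unique fixed probability is the unique stationary measure, because $\mathcal P$ commutes with $\mathcal L_\varepsilon$. This measure has a density $\rho_\varepsilon$.

Let $\varphi$ be the probability density proportional to $(1-x^2/a_1^2)_+$. The interval $U(2a_1)$ is ripe. By Lemma 13(a) and Lemma 1 with $\chi=0$, the measures $\mathcal L_\varepsilon^n\varphi$ and $\mathcal L^n\varphi$ have a common part of mass at least $1-C\kappa^2-Cn/H$. Hence
$$\|\mathcal L_\varepsilon^n\varphi-\mathcal L^n\varphi\|_1\le C\kappa^2+Cn/H,$$
where $C$ does not depend on $\kappa$.

For fixed $m$, the operator $\mathcal P^m$ involves only $o(H)$ steps. Since $T\to\infty$, (F1) gives $\|\mathcal P^m\varphi-\rho\|_1\le C\kappa^2+o(1)$. Therefore
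$$\|\rho_\varepsilon-\rho\|_1\le2(1-p/2)^m+C\kappa^2+o(1).$$

Let $\varepsilon\to0$ along the subsequence, and then let $m\to\infty$. The original sequence was arbitrary. So uniqueness holds for all small $\varepsilon$, and $\limsup_{\varepsilon\to0}\|\rho_\varepsilon-\rho\|_1\le C\kappa^2$. Finally let $\kappa\to0$. ∎
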